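# The non-Gorenstein boundary of K-moduli of Fano threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study K-semistable limits of smooth Fano threefolds of volume at least 8, that is, of 99 of the 105 families. We prove that such a limit is Gorenstein canonical with base-point free anticanonical system, unless it degenerates to one of four explicit kinds of threefolds with a $\mathbb G_m$-action. The exceptions occur in exactly five families and are never K-stable. In particular, every K-semistable limit of prime Fano threefolds of genus at least 6 is Gorenstein, and this fails in genus 5.

The proof replaces local volume estimates by the projective geometry of the anticanonical map. As an application, we show that all but two K-polystable limits of del Pezzo threefolds of degree one are weighted sextic hypersurfaces.

## 1. Introduction

Every family of Kähler–Einstein Fano threefolds is compactified by its K-moduli space. To describe this space, one must first control the singular varieties that it adds. The decisive question is whether they are Gorenstein. If they are, they contain anticanonical K3 surfaces with ADE singularities, and the theory of K3 surfaces becomes available. This is where Kaloghiros, Liu, Petracci and Zhao [KLPZ] begin their description of the K-moduli of $V_{22}$.

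Limits are known to be Gorenstein in volume at least 20 [LX19, LZ25]. The proof bounds the local volumes of their singularities from below, and this bound weakens as the volume drops. We answer the question in every volume at least 8 and classify the exceptions.

### 1.1. Non-Gorenstein points of K-moduli

Most exceptions come from one construction. Let $\Sigma$ be a Du Val del Pezzo surface of degree $g+1$. On its minimal resolution $\Sigma'$, take conic fibration classes $f_1,f_2$, possibly equal, and a nonzero section $G$ of $-4K_{\Sigma'}-(g-3)(f_1+f_2)$. Inside $\operatorname{Cox}(\Sigma')[u,v]/(uv-G)$, consider the algebra generated by

$$H^0(-K_{\Sigma'})\ \text{ in degree 1},\qquad v\,H^0((g-3)f_1)\ \text{ and }\ u\,H^0((g-3)f_2)\ \text{ in degree 2}.$$

We denote its Proj by $X(\Sigma,f_1,f_2,G)$.

**Theorem 1.1.** *Let $X$ be a K-semistable $\mathbb Q$-Gorenstein smoothable $\mathbb Q$-Fano threefold with $(-K_X)^3\ge 8$. Then exactly one of the following holds.*

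1. *$X$ is Gorenstein canonical and $|-K_X|$ is base-point free.*
2. *$X$ has Gorenstein index 2 or 3 and is not K-stable. Its K-polystable degeneration has one of the following types.*

| Type | Volume | Index | Threefold |
|---|---|---|---|
| I | 12 | 2 | $\mathbb P^1\times\{uv=G_8(x_0,x_1)\}\subset\mathbb P^1\times\mathbb P(1,1,4,4)$ |
| II | 12 | 2 | $\{uv=G_{4,4}(x_0,x_1;y_0,y_1)\}\subset\mathbb P(1,1,4)\times\mathbb P(1,1,4)$ |
| III | 8 | 2 | $X(\Sigma,f_1,f_2,G)$ with $\Sigma$ of degree 6 |
| IV | 8 | 3 | $W/\boldsymbol\mu_3$ |

*Here $W$ is the cubic $\{z_1z_2z_3+z_4^3+z_5^3=0\}\subset\mathbb P^4$, and $\boldsymbol\mu_3$ acts with weights $(1,2,0,0,0)$. All four types occur.*

**Theorem 1.2.** *A family of smooth Fano threefolds of volume at least 8 has a non-Gorenstein K-semistable limit if and only if it is one of № 1.4, 1.11, 2.3, 2.6 and 9.1. In particular, all K-semistable limits of prime Fano threefolds of genus $g\ge6$ are Gorenstein canonical, and this is false for $g=5$.*

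Hence, for the other 94 families, every K-semistable limit has an anticanonical ADE K3 surface. The forgetful map from Fano–K3 pairs to K-moduli, on which [KLPZ] is built, is therefore surjective for all of them. They include the Gushel–Mukai threefolds and the prime Fano threefolds of genus 7.

The K-moduli of del Pezzo threefolds of degrees 4, 3 and 2 are described in [SS], [LX19] and [ADL]. In degree 1 we obtain the following.

**Theorem 1.3.** *A K-polystable limit of smooth del Pezzo threefolds of degree one is a sextic hypersurface in $\mathbb P(1,1,1,2,3)$, or $W/\boldsymbol\mu_3$, or $\mathbb P^3/Q_8$. Here the quaternion group $Q_8\subset\mathrm{SL}_2$ acts on two of the coordinates. Both quotients occur.*

Theorem 1.1 fails in volume 6. Indeed, the product of $\mathbb P^1$ and a smooth del Pezzo surface of degree one is K-polystable and has anticanonical base points. We do not treat the six families of volume at most 6, and we do not determine which data in types I–III give K-polystable threefolds.

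### 1.2. General framework: finite models

Let $\mathscr X$ be a smoothing of $X$ over $\mathbb C[[t]]$, and write $(-K_X)^3=2g-2$. The sections of $-K_{\mathscr X}$ define a rational map to $\mathbb P^{g+1}_{\mathbb C[[t]]}$. Normalizing this projective space in the function field of $\mathscr X$ gives a second family $\mathscr Y$ with the same generic fiber. After a base change its central fiber is reduced, and we call it the *finite model*.

**Theorem 1.4.** *In the setting of Theorem 1.1, either $\mathscr Y=\mathscr X$, or the central fiber of $\mathscr Y$ consists of two threefolds of minimal degree $g-1$ glued along a Du Val del Pezzo surface of degree $g+1$.*

### 1.3. Outline of the proof

K-semistability bounds the barycenters of Okounkov bodies of $-K_X$. By convexity, a barycenter can be estimated once about half of the body, or one large slice of it, is known.

If the anticanonical image of $X$ is a threefold, sections pulled back from it fill at least half of the body. This forces the image to have minimal degree, unless $|-K_X|$ is free. If the image is a surface, the central fiber of $\mathscr Y$ is singular along it. A curve section of that fiber then has arithmetic genus $g$ and at least $g$ singular points, which leaves few possibilities. These arguments prove Theorem 1.4 in Section 4.

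In the second case of Theorem 1.4, a lifting argument from Section 3 recovers a degeneration of the whole anticanonical ring of $X$ from the two components. Section 5 tests the resulting threefolds for stability and constructs the examples.

### 1.4. History and prior work

The moduli continuity method goes back to [MM] and [OSS], and the surfaces in type I appear in [OSS]. For threefolds, the Gorenstein property in volume at least 20 is due to Liu–Xu and Liu–Zhao [LX19, LZ25]. Very ampleness of $-K_X$ in that range is [KLPZ, Theorem 3.1]. We use both results, so our arguments concern $5\le g\le10$. Liu [Liu] proved that in volume at least 11 every non-Gorenstein point is a cyclic quotient of a $cA_{\le2}$ point. See [CKSZ] for a recent application of these tools.

The threefolds $X(\Sigma,f_1,f_2,G)$ are analogues of the $(2,2,4)$ complete intersections that Abban, Cheltsov, Kasprzyk, Liu and Petracci [ACKLP] found among limits of quartics. They are also close to the Casagrande–Druel varieties of [CDFKM]. Concavity of restricted volumes was used in K-stability by Fujita [Fuj19b]. The first step of Lemma 2.3 follows Jiang [Jia].

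### 1.5. Conventions and notations

- We work over $\mathbb C$ and put $O=\mathbb C[[t]]$ and $K=\mathbb C((t))$. Script letters denote families over $O$.
- Families of smooth Fano threefolds have their usual numbers. The family № 9.1 consists of products of $\mathbb P^1$ with a del Pezzo surface of degree 2. For the classification, see [IP].
- We write $V=(-K_X)^3$ and $R=\bigoplus R_m=\bigoplus H^0(X,-mK_X)$.
- $H$ is a hyperplane class or its pullback. Projective bundles parametrize quotients.
- The *volume* of a graded algebra $A$ is $\limsup 6\dim A_m/m^3$.

## 2. Preliminaries

### 2.1. K-stability and weights

Let $X$ be a $\mathbb Q$-Fano threefold with $R_1\neq0$, and let $E$ be a prime divisor over $X$. Take a general $s_0\in R_1$, and let $\Omega=1/s_0$ be the corresponding rational 3-form. For $s\in R_m$, set

$$\operatorname{wt}_E(s)=\operatorname{ord}_E(s/s_0^m),\qquad a(E)=1+\operatorname{ord}_E\Omega=A_X(E)-\operatorname{ord}_E s_0,\qquad \mu(E)=S_X(E)-\operatorname{ord}_E s_0 .$$

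Then $\beta_X(E)=a(E)-\mu(E)$. The number $\mu(E)$ is the *mean weight*: it is the limit of the largest average of $\operatorname{wt}_E/m$ over a basis of $R_m$ [BJ]. We extend the notation homogeneously to positive multiples of $\operatorname{ord}_E$.

**Theorem 2.1** ([Fuj19a, Li, LX14, LWX]). *If $X$ is K-semistable, then $\mu(E)\le a(E)$. Suppose that equality holds and $\operatorname{gr}_ER$ is finitely generated. Then $X$ is not K-stable, and it degenerates to the K-semistable $\mathbb Q$-Fano variety $\operatorname{Proj}\operatorname{gr}_ER$. If $X$ is K-polystable, this variety is isomorphic to $X$.*

Take an Okounkov body of $R$ whose first coordinate is $\operatorname{wt}_E$ [LM]. Let $r(x)$ be twice the area of its slice at height $x$. Then $\sqrt r$ is concave on its support, and $3\int r=V$ and $3\int xr=V\mu(E)$. Put

$$n(\tau)=3\int_{-\infty}^\tau r\,dx,\qquad p(\tau)=3\int_\tau^\infty (x-\tau)\,r\,dx .$$

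We will use two elementary bounds.

- If a subalgebra of volume $U$ has only nonnegative weights, then $n(0)\le V-U$.
- If, for divisible $m$, the sections of weight $\tau m$ have at least $\rho m^2/2+o(m^2)$ independent leading terms along $E$, then $r(\tau)\ge\rho$. This follows by counting lattice points in the slice.

**Lemma 2.2.**

1. *If $n(0)<\frac{27}{64}V$, then $\mu(E)>0$.*
2. *If $r(\tau)>0$, then $V(\mu(E)-\tau)\ge p(\tau)-\dfrac{n(\tau)^2}{4r(\tau)}$.*
3. *If $r(\tau)>0$, then $\mu(E)\ge\tau-\dfrac{V}{4r(\tau)}$. In case of equality, $r$ is supported on $[\tau-V/r(\tau),\tau]$, and $\sqrt r$ grows linearly from $0$ on this interval.*

*Proof.* By Grünbaum's inequality [Grü], a closed half-space containing the barycenter contains at least $(3/4)^3$ of the body. This gives (1).

For (2), replace the part of the body below $\tau$ by a cone with the same base and the same volume. The cone has height $n(\tau)/r(\tau)$, and its barycenter lies a quarter of that height below $\tau$. By concavity of $\sqrt r$, the replacement moves mass only downwards. This proves (2). Statement (3) follows because $p(\tau)\geq 0$ and $n(\tau)\le V$. ∎

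### 2.2. Pencils

**Lemma 2.3.** *Let $X$ be K-semistable. Suppose that $-K_X\sim bF+D$, where $D\ge0$ and $F$ is a general member of a pencil without fixed components. Then $b\le4$.*

*If $b=4$, then $D=0$, and a basis $z_1,z_2$ of the pencil is a regular sequence in $R^\sharp=\bigoplus H^0(X,kF)$. The quotient $R'=R^\sharp/(z_1,z_2)$ is $\mathbb C[z_3,z_4]^\Gamma$ for a finite group $\Gamma\subset\mathrm{SL}_2$. Either $\Gamma$ is cyclic and $R'_2\ne0$, or $\Gamma$ is non-abelian and $R'$ has the standard grading, which is concentrated in even degrees.*

*Proof.* For a component $F'$ of $F$, we have $\operatorname{vol}(-K_X-xF')\ge V(1-x/b)^3$. Hence $1\ge S_X(F')\ge b/4$.

Let $b=4$, so that equality holds throughout. Adding a nonzero effective divisor to an ample divisor increases its volume [FKL, Theorem B]. Therefore $F=F'$ and $D=0$. The ring $R^\sharp$ is then klt and Gorenstein, with canonical module $R^\sharp(-4)$, and $z_1,z_2$ is a regular sequence.

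Let $F_i=\operatorname{div}z_i$ and $x\in F_1\cap F_2$. Extend $z_1,z_2$ to a homogeneous system of parameters $z_1,z_2,h,h'$ with $h(x)=0$. The ring $R^\sharp$ is free over the polynomial ring on these elements. Averaging over a monomial basis gives, for every $E$,

$$A_X(E)\ \ge\ S_X(E)\ \ge\ \operatorname{ord}_Ez_1+\operatorname{ord}_Ez_2+\frac{\operatorname{ord}_Eh}{\deg h}.\tag{2.1}$$

So $(X,F_1+F_2)$ is lc, and no point of $F_1\cap F_2$ is an lc center. Since $-K_X-F_1-F_2$ is ample, the cone $(\operatorname{Spec}R^\sharp,\operatorname{div}z_1z_2)$ is lc and its vertex is not an lc center.

The components of $\operatorname{Spec}R'$ are thus minimal lc centers. All of them contain the vertex, so there is only one, and it is normal with rational singularities [Kaw]. By adjunction, $z_1,z_2$ generate the maximal ideal at its generic point. As $R'$ is Gorenstein, it is reduced, and hence Du Val or regular. Its canonical module is $R'(-2)$.

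The grading lifts to a linear one on $\mathbb C[z_3,z_4]$ that commutes with $\Gamma$ and satisfies $\deg z_3+\deg z_4=2$. If $\Gamma$ is cyclic, we may take it diagonal, and then $z_3z_4\in R'_2$. Otherwise both degrees are 1 by Schur's lemma, and $-1\in\Gamma$. ∎

**Corollary 2.4.** *If $X$ is K-semistable and its anticanonical image is a rational normal surface scroll of degree at least 5, then this scroll is $S(2,3)$ or $S(3,3)$.*

*Proof.* Let the scroll be $S(b',b)$ with $b'\le b$. Lemma 2.3, applied to the ruling, gives $b\le4$. Suppose that $b=4$. Then $b'\ge1$, and

$$R^\sharp_4=\operatorname{Sym}^4\langle z_1,z_2\rangle\oplus y\operatorname{Sym}^{b'}\langle z_1,z_2\rangle$$

for some $y\in R^\sharp_{4-b'}$ outside $\mathbb C[z_1,z_2]$. Thus $R'_4=0$. Since $R'$ is a domain, $R_1'=R_2'=0$. The existence of $y$ then forces $R_3'\ne0$, contradicting Lemma 2.3. ∎

### 2.3. Threefolds of minimal degree

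A nondegenerate threefold $Y\subset\mathbb P^{d+2}$ of degree $d\ge4$ is either the Veronese cone $\mathbb P(1,1,1,2)$, with $d=4$, or a scroll [EH]. A scroll is the image of $\mathbb P(\mathcal E)$ for a nef bundle $\mathcal E$ of rank 3 and degree $d$ on $\mathbb P^1$. We write $f$ for the fiber class. The map $\mathbb P(\mathcal E)\to Y$ contracts a divisor only if $Y=S(0,0,d)$. In that case the divisor maps to a line and has negative discrepancy.

We need two results of T. Fujita; see [Fuj89] and [Fuj90, §§5, 6, 8, 9].

- **(F1)** Let $H$ be ample and base-point free on a normal projective variety of dimension at most 3. If the general curve section is rational, then $|H|$ embeds the variety with minimal degree.
- **(F2)** A nondegenerate threefold of degree $d\ge8$ in $\mathbb P^{d+1}$ is either a finite birational projection of a threefold of minimal degree, or normal with $K\sim-2H$. In the second case it is a cone or the quadratic Veronese embedding of $\mathbb P^3$.

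Let $\Sigma\geq 0$ be a Weil divisor on $Y$ with $K_Y+\Sigma+H\sim0$. Its ideal sheaf is $\omega_Y(1)$. Hence $\Sigma$ has degree $d+2$, spans $\mathbb P^{d+2}$, and is arithmetically Gorenstein with $\omega_\Sigma=\mathcal O(-1)$. If $Y$ is a scroll, the crepant pullback $\widetilde\Sigma\subset\mathbb P(\mathcal E)$ is effective of class $2H-(d-2)f$, and it contains any exceptional divisor.

Suppose that $\Sigma$ is integral and rational, and that its general hyperplane section is irrational. That section has arithmetic genus one, so it is smooth. Then $\Sigma$ is normal, and hence a Du Val del Pezzo surface [HW]. We call such a pair $(Y,\Sigma)$ a *del Pezzo pair*, and we set

$$B(Y)=\bigoplus_{m,j\ge0}B_{m,j},\qquad B_{m,j}=H^0(Y,mH-j\Sigma)\big/H^0(Y,mH-(j+1)\Sigma).$$

Let $\theta(Y)$ be the asymptotic mean of $j/m$. There are two kinds of del Pezzo pairs.

**(S)** $Y$ is a scroll. It is not $S(0,0,d)$, since $\Sigma$ is not covered by lines. The planes of $Y$ cut out a conic fibration $f$ on the minimal resolution $\Sigma'$, so $d\le6$. Computing on $\mathbb P(\mathcal E)$ shows that $\bigoplus H^0(mH-j\Sigma)$ is generated in bidegrees $(1,0)$ and $(2,1)$. It also gives

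$$B_{m,j}=H^0\big(\Sigma',(m-2j)H+(d-2)jf\big),\qquad \theta(Y)=\frac1d\int_0^{1/2}\big((1-2x)H+(d-2)xf\big)^3dx=\frac{3d-2}{16d}.$$

In particular, $\theta(Y)=5/32$ for $d=4$.

**(V)** $Y=\mathbb P(1,1,1,2)$ and $H=\mathcal O(2)$. In suitable coordinates, $\Sigma$ is given by $\sigma=x_1y+c(x_2,x_3)$, where the cubic form $c$ contains $x_3^3$. The ring $B(Y)$ is the even part of $\mathbb C[x_1,x_2,x_3,y,u]/(\sigma)$ with $\deg u=3$. The algebra $\bigoplus H^0(mH-j\Sigma)$ needs one further generator, $\sigma^2$, of bidegree $(3,2)$. We have $\theta(Y)=1/6$.

In case (V), the vertex $P$ of $Y$ is an $A_1$-point of $\Sigma$. Its exceptional curve $C$ gives $(x_1,x_2,x_3,y)$ the weights $(\frac32,\frac12,\frac12,0)$. The ring above is free over $\mathbb C[x_1,x_2,y,u]$. So if $u$ is given weight $\gamma$, a monomial basis of $B(Y)$ has mean weight

$$1+\gamma/6.\tag{2.2}$$

## 3. Finite models of degenerations

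This section does not use K-stability.

### 3.1. Construction

Let $X_K$ be a smooth Fano threefold over $K$ of volume $V=2g-2\ge8$. Its anticanonical system is base-point free [IP], and its anticanonical ring has Hilbert series

$$\frac{1+(g-2)\tau+(g-2)\tau^2+\tau^3}{(1-\tau)^4}.\tag{3.1}$$

A basis of $H^0(-K_{X_K})$ defines a finite map $X_K\to\mathbb P^{g+1}_K$. Let $\mathscr Y$ be the normalization of $\mathbb P^{g+1}_O$ in the function field of $X_K$. After adjoining a root of $t$, its central fiber $Y_0$ is reduced. We always assume this, and call $\mathscr Y$ a *finite model*.

Two general hyperplanes defined over $\mathbb C$ cut out a normal family of curves $\mathscr C\subset\mathscr Y$. They avoid the non-Cohen–Macaulay locus, which has codimension at least 3. So the central fiber $C_0$ is reduced and connected, of arithmetic genus $g$. Its components correspond to those of $Y_0$.

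Let $w$ be an integer-valued divisorial valuation of the function field with $w(t)=1$. For $s\in H^0(-mK_{X_K})$, put $w(s)=w(s/s_0^m)$, where $s_0$ is a general linear form. The *leading term* of $s$ is the class of $t^{-w(s)}s$ in

$$R(w)=\bigoplus_m\{w\ge0\}/\{w>0\}.$$

This ring has Hilbert series (3.1).

For a $\mathbb Q$-Gorenstein smoothing $\mathscr X$ of $X$, we use an $O$-basis of $H^0(\mathscr X,-K_{\mathscr X})$ and take $w=\operatorname{ord}_X$. Then $R(w)=R$ by Kawamata–Viehweg vanishing. We write $Z\subset Y_0$ for the center of $w$. It is finite over the anticanonical image of $X$, which spans $\mathbb P^{g+1}$. Pullback from the normalization $Z^\nu$ gives inclusions

$$H^0(Z^\nu,mH)\subset R_m,\quad\text{with equality for }m=1.\tag{3.2}$$

If $Z=Y_0$, then $\mathscr X$ and $\mathscr Y$ have the same section ring. In that case $\mathscr X=\mathscr Y$, and $-K_X=H$ is Cartier and base-point free.

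### 3.2. Binary models

We call $\mathscr Y$ *binary* if $Y_0=Y_1\cup Y_2$, each $Y_i$ embeds in $\mathbb P^{g+1}$ with minimal degree $g-1$, and the divisorial part $\Sigma$ of the scheme $Y_1\cap Y_2$ is reduced.

In this case $C_0$ consists of two smooth rational curves meeting in $g+1$ nodes. The class $K_{\mathscr Y}+H$ is a multiple of $Y_1$ and has degree zero on both curves, so it is trivial. Adjunction gives

$$K_{Y_i}+\Sigma+H\sim0 .$$

At the generic point of a component $\Sigma_\alpha$ of $\Sigma$, the completed local ring of $\mathscr Y$ is

$$\mathbb C(\Sigma_\alpha)[[u,v,t]]/(uv-t^{\ell_\alpha}),\qquad Y_1=\{u=t=0\},\quad Y_2=\{v=t=0\}.$$

Each element has a unique expansion $\sum_{j\ge0}c_j(t)u^j+\sum_{j>0}c_{-j}(t)v^j$. The expansion shows the following for a regular section $s$.

- **(L1)** If $\operatorname{ord}_{Y_1}s=\lambda$, its leading term on $Y_1$ has a pole of order at most $\lambda/\ell_\alpha$ along $\Sigma_\alpha$. It has no poles outside $\Sigma$.
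- **(L2)** If $\operatorname{ord}_{Y_1}s\ge j\ell_\alpha$, then $s=u^js'$ with $s'$ regular. The restriction $s'|_{\Sigma_\alpha}$ is the coefficient of $u^j$ in $s|_{Y_2}$.

For $0<k\le\ell_\alpha$, let $w_k$ be the monomial valuation with $w_k(t)=1$ and $w_k(u)=k$. Then $w_{\ell_\alpha}=\operatorname{ord}_{Y_1}$, and the other $w_k$ are the exceptional divisors of the minimal resolution. For $k<\ell_\alpha$, the residue field is $\mathbb C(\Sigma_\alpha)(\bar u)$, where $\bar u=u/t^k$. The form $\Omega$ reduces to

$$\frac{d\bar u}{\bar u}\wedge\operatorname{Res}_{\Sigma_\alpha}(\Omega|_{Y_2}).\tag{3.3}$$

Put $\ell=\min\ell_\alpha$ and $\mathscr R_m=H^0(\mathscr Y,mH)$.

**Lemma 3.1.** *Let $\mathscr Y$ be binary. The following statements hold, also with $Y_1$ and $Y_2$ exchanged.*

1. *The sequence $0\to H^0(Y_2,mH-\Sigma)\to\mathscr R_m/t\to H^0(Y_1,mH)\to0$ is exact. In particular, $Y_0$ is the pushout of $Y_1$ and $Y_2$ along $\Sigma$.*
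2. *Every element of $H^0(Y_2,2H-\Sigma)$ lifts to some $q\in\mathscr R_2$ with $\operatorname{ord}_{Y_1}q\ge\ell$.*
3. *If the $(Y_i,\Sigma)$ are del Pezzo pairs, every element of $H^0(Y_2,mH-j\Sigma)$ lifts to some $s\in\mathscr R_m$ with $\operatorname{ord}_{Y_1}s\ge j\ell$.*

*Proof.* (1) Since $Y_0$ is reduced, the kernel of restriction to $Y_1$ injects into $H^0(Y_2,mH-\Sigma)$. The right-hand term has Hilbert numerator $1+(g-2)\tau$. By duality, the left-hand term has numerator $(g-2)\tau^2+\tau^3$. Comparison with (3.1) gives exactness.

(2) Take a lift $q$ that vanishes on $Y_1$, and let $\lambda=\operatorname{ord}_{Y_1}q$. If $\lambda<\ell$, its leading term is regular by (L1), and so lifts to $\mathscr R_2$ by (1). Subtracting $t^\lambda$ times this lift raises $\lambda$ and leaves $q|_{Y_2}$ unchanged. We repeat this until $\lambda\ge\ell$.

(3) It suffices to lift generators, so only $\sigma^2$ in case (V) remains. Let $q_i$ lift $\sigma x_i$ as in (2). Let $s$ be a lift of $\sigma^2$ with $0<\lambda=\operatorname{ord}_{Y_1}s<2\ell$. Its leading term has at most a simple pole along $\Sigma$. If there is no pole, we raise $\lambda$ as before. If there is one, then $\lambda>\ell$, because the coefficient of $u$ in $s$ is divisible by $t$.

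At all but finitely many points of $\Sigma$, the fiber $Y_0$ has normal crossings by (1). There $\mathscr Y$ has formal equation $uv=t^\ell G(\xi_1,\xi_2,t)$. Expanding in $u$ and $v$ shows that the polar part of the leading term of $s$ is a regular multiple of $G|_{t=0}/v$. For $q_i$ the multiple is $x_i$, up to a unit independent of $i$.

The quotient of the polar part for $s$ by the common factor of those for the $q_i$ is therefore a section of $\mathcal O_\Sigma(3)$ outside a finite set. Since $\Sigma$ is normal, this section is a polynomial $\sum h_ix_i$ with $h_i\in H^0(H)$. Subtracting $t^{\lambda-\ell}\sum h_iq_i$ from $s$ removes the pole, and we can raise $\lambda$ again. ∎

A *double cone* is the Proj of a bigraded domain whose parts of weight $\ge0$ and $\le0$ are $B(Y_1)$ and $B(Y_2)$, with the sign of $j$ reversed on the latter.

**Proposition 3.2.** *Let $\mathscr Y$ be binary, with both $(Y_i,\Sigma)$ del Pezzo pairs. Let $R=R(w_k)$ with $0<k\le\ell$. Let $E$ be the divisor $\bar u=\infty$ if $k<\ell$, and the divisor $\Sigma\subset Y_1$ if $k=\ell$. Then $\operatorname{gr}_ER$ is the ring of a double cone, and it equals $R$ if $k<\ell$. Moreover,*

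$$a(E)=0,\qquad\mu(E)=\tfrac12\big(\theta(Y_1)-\theta(Y_2)\big).$$

*If both pairs are of kind (S), the double cone is some $X(\Sigma,f_1,f_2,G)$. If both are of kind (V), it is*

$$\{x_1y+c(x_2,x_3)=0,\ uv=G_6(x,y)\}\subset\mathbb P(1,1,1,2,3,3).\tag{3.4}$$

*Proof.* By Lemma 3.1(3) and (L2), the ring $B(Y_2)$ embeds in $\operatorname{gr}_ER$, with $B_{m,j}$ in weight $-j$. If $k<\ell$, then $B(Y_1)$ embeds symmetrically, and all the leading terms in $R$ are already homogeneous in $\bar u$. If $k=\ell$, then $B(Y_1)$ embeds because $H^0(Y_1,mH)\subset R_m$. By Lemma 3.1(1), these two subrings account for the whole Hilbert series. This proves the first assertion and the formula for $\mu(E)$. The form $\Omega$ has a simple pole along $E$, so $a(E)=0$.

In case (S), the generators of bidegree $(2,\pm1)$ are $vh_1$ and $uh_2$, with $h_i\in H^0((g-3)f_i)$. Their products $Gh_1h_2$ lie in $H^0(\Sigma,4H)$. The pencils are free on $\Sigma'$, so $G$ is regular.

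In case (V), the two classes $\mathcal O_\Sigma(1)$ agree. Otherwise their difference would be 2-torsion and would give a double cover that is a Du Val del Pezzo surface of degree 12. The same argument then gives $G\in H^0(\mathcal O_\Sigma(6))$. ∎

## 4. The anticanonical image of a K-semistable limit

In this section $X$ is K-semistable, $\mathscr X$ is a smoothing, $5\le g\le10$, and $Z\ne Y_0$.

The center $Z$ is not a curve. Otherwise, some section of $R_1$ would vanish to order at least $g+1$ along a general fiber $F$ of $X\dashrightarrow Z$. Each component of $F$ would then have $S_X\ge(g+1)/4>1$. So $\dim Z$ is 3 or 2.

### 4.1. Image of dimension three

Suppose that $Z=Y_1$ is a component of $Y_0$. Let $Y=Z^\nu$, which is birational to $X$, and let $d=H^3\cdot Y\ge g-1$. Define $\Sigma$ on $Y$ by $\operatorname{div}\Omega=-\operatorname{div}s_0-\Sigma$. Then $K_Y+\Sigma+H\sim0$, and $a(E)$ is the log discrepancy of $E$ with respect to $(Y,\Sigma)$.

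**Lemma 4.1.** *The divisor $\Sigma$ is effective and nonzero. Its support contains every divisor along which $Y_1$ meets another component of $Y_0$.*

*Proof.* Let $\mathscr C=\{s_1=s_2=0\}$, and let $C_1$ be its component in $Y_1$. Contract all other components [BLR, §6.7]. We obtain a normal family whose central fiber $C'$ is integral of arithmetic genus $g$.

For $s\in H^0(\mathscr X,-K_{\mathscr X})$, the residue of $s/(s_1s_2)$ is a 1-form on the generic fiber of $\mathscr C$ that is regular along $C_1$. These forms restrict to $g$ independent sections of $\omega_{C'}$, hence to a basis. On the normalization of $C'$, they generate $\omega(\Sigma)$.

The sheaf $\omega_{C'}$ is globally generated [KM]. It contains the regular forms of the normalization, and it contains a form with a pole on any given branch of a singular point. So $\Sigma\ge0$, and $\Sigma$ contains every point lying over a singularity of $C'$.

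Near a smooth point of $C'$, the forms define a morphism from the contracted family to projective space. Since $H$ is ample on $\mathscr C$, no component is contracted to such a point. Finally, $C_0$ is connected and reducible, so $\Sigma\neq0$. ∎

**Proposition 4.2.** *If $\dim Z=3$, then $\mathscr Y$ is binary, both $(Y_i,\Sigma)$ are del Pezzo pairs, and $w=\operatorname{ord}_{Y_1}$.*

*Proof.* A component of $\Sigma$ has $a\le0$, and the algebra in (3.2) has nonnegative weights along it. Lemma 2.2(1) gives $d\le\frac{37}{32}(g-1)$. Thus either $d=g-1$, or $d=g\ge8$. In both cases $Y$ is birational to its image.

We record two further estimates. First, suppose that a component $\Sigma_1$ of $\Sigma$ satisfies $\Sigma_1\sim_{\mathbb Q}cH$. Then $r(0)\ge cd$ and $p(0)\ge d/(4c)$. Lemma 2.2(2) gives

$$V\mu(\Sigma_1)\ \ge\ \frac{d^2-n(0)^2}{4cd},\qquad\text{where } n(0)\le V-d\le d.\tag{4.1}$$

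Second, $Y$ and $\Sigma$ cannot be cones with a common vertex. The blowup of that vertex would have $a=0$, by adjunction on a general ruling, and $r(1)\ge d$. Lemma 2.2(3) would then give $\mu\ge\frac12$.

**Case 1: $d=g$.** By (3.2) and (F2), we have $\Sigma\sim H$, and $Y$ is $\mathbb P^3$ or a cone. If it is a cone, the hyperplane section $\Sigma$ avoids the vertex and so is integral. Thus (4.1) applies in both cases. It gives $\mu>0$, a contradiction.

**Case 2: $Y$ is the Veronese cone.** By (4.1), the divisor $\Sigma$ is reduced, and $n(0)=d$ for each of its components.

Suppose that $\Sigma$ is reducible. Since $\dim R_2=25>22=h^0(Y,2H)$, some $s\in R_2$ has a pole along a prime divisor $D\subset Y$. Choose a component $\Sigma_1\ne D$. Multiply $s$ by a section whose divisor is a large multiple of $\Sigma_1$. The product $s'\in R_m$ has nonnegative weight along $\Sigma_1$ and a pole along $D$.

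On a resolution, $s'$ and $H^0(Y,mH)$ span a system whose moving part is a nef divisor $mH+D'$ with $D'\ge D$. Its cube exceeds $m^3d$. Hence $n(0)<d$ for $\Sigma_1$, a contradiction.

So $\Sigma$ is an integral cubic. It is not a cone, so its equation involves $y$. Therefore $(Y,\Sigma)$ is of kind (V).

**Case 3: $Y$ is a scroll.** The divisor $\widetilde\Sigma$ is defined by a quadratic form in $H^0(\operatorname{Sym}^2\mathcal E\otimes\mathcal O(2-d))$. Its discriminant is a section of $\mathcal O(6-d)$.

Suppose that the discriminant is zero. We claim that $\widetilde\Sigma$ is singular along a section defined by an exact sequence

$$0\to\mathcal E'\to\mathcal E\to\mathcal O(e)\to0\qquad\text{with } e\le d/2.$$

If the form has generic rank two, take the vertices of the conics. The induced binary form has a nonzero discriminant of degree $2(d-e)-2(d-2)$, so $e\le2$. If the rank is one, the form is supported on a line subbundle $\mathcal L\subset\mathcal E$ of positive degree. We then take a quotient of $\mathcal E/\mathcal L$ of least degree. This proves the claim.

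Let $E$ be the exceptional divisor of the blowup of this section, so that $a(E)\le0$. The sections of $\operatorname{Sym}^m\mathcal E'$ have weight $m$. Hence

$$r(1)\ge d-e\ge V/4,$$

and the first inequality is strict unless $\mathcal E'$ is nef. Since $\mu(E)\le0$, equality holds in Lemma 2.2(3). Thus $e=d/2$, the bundle $\mathcal E'$ is nef, and $r(x)=e\,(x+3)^2/16$ on $[-3,1]$.

By nefness, every section of $\operatorname{Sym}^j\mathcal E'\otimes\mathcal O((m-j)e)$ occurs as a leading term. This gives $r(x)\ge e(2x-x^2)$ on $[0,1]$, a contradiction at $x=3/4$.

So the discriminant is nonzero, and it has at most two zeros. A fiber contained in $\widetilde\Sigma$ would contribute at least three zeros. A double line along which $\widetilde\Sigma$ is singular would contribute at least four. Hence $\widetilde\Sigma$ is a conic bundle over $\mathbb P^1$ with isolated singularities, and $(Y,\Sigma)$ is of kind (S).

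In Cases 2 and 3 we have $Y=Y_1$. By Lemma 4.1, another component $Y_2$ contains $\Sigma$. Its image spans $\mathbb P^{g+1}$, so it has degree at least $g-1$. Thus $Y_0=Y_1\cup Y_2$, with both components of minimal degree. Their curve sections meet in a scheme of length $g+1=\deg\Sigma$, so $\mathscr Y$ is binary. ∎

### 4.2. Image of dimension two

**Proposition 4.3.** *If $\dim Z=2$, then $\mathscr Y$ is binary with $\Sigma=Z$, both $(Y_i,\Sigma)$ are del Pezzo pairs, and $w=w_k$ for some $0<k<\ell$.*

*Proof.* Put $e=H^2\cdot Z\ge g$.

**Step 1: $w$ is a divisor on every resolution of the two-dimensional local scheme $\operatorname{Spec}\mathcal O_{\mathscr Y,Z}$.**

Otherwise $w$ is obtained from some resolution by a nonempty sequence of point blowups. Since $w(t)=1$, the last center is a regular point of the central fiber. Let $t,z$ be parameters there.

The form $\Omega$ has no horizontal zero or pole near this point. So its reduction along $w$ is $d(z/t)\wedge\eta$, where $\eta$ is a nonzero 2-form on the residue field of the point. The divisor $E$ over $X$ given by $z/t=\infty$ therefore has $a(E)=-1$.

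On the other hand, $E$ dominates $Z$, so $r(0)\ge e$ by (3.2). Lemma 2.2(3) gives $\mu(E)\ge-V/(4g)>-1$, a contradiction. In particular, $Y_0$ is singular along $Z$.

**Step 2: the components through $Z$.**

Each such component has degree at least $g-1$, so there are at most two. If there are two, they make up $Y_0$ and both have minimal degree. Their curve sections meet in a scheme of length $g+1$. So $\mathscr Y$ is binary, and one of the following holds:

- $\Sigma=Z$ and $e=g+1$;
- $\Sigma=Z+\Pi$ for a plane $\Pi$, and $e=g$.

If there is only one component through $Z$, its curve section $C_1$ has at least $e$ singular points and arithmetic genus at most $g$. Hence $e=g$, and $C_1$ is rational with exactly $g$ nodes or cusps.

The line bundle $H|_{C_1}$ has at least $g$ sections and degree at most $2g-2$. By Riemann–Roch, it is $\omega_{C_1}$. So $Y_0$ is irreducible and $K_{\mathscr Y}+H\sim0$. By (F1), its normalization is a scroll. The conductor $D$ lies over $Z$ and satisfies $K+D+H\sim0$.

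**Step 3: the geometry when $e=g$.**

In this case $Z$ has minimal degree. By Corollary 2.4, it is $S(2,3)$ or $S(3,3)$. Its only lines are its rulings, which are disjoint, and it contains at most one smooth conic.

Let $(Y,D)$ be $(Y_i,\Sigma)$ in the binary case, and the normalization with its conductor otherwise. The Veronese cone contains no plane, so $Y$ is a scroll. A general fiber of $\mathbb P(\mathcal E)$ maps isomorphically onto a plane $\Lambda\subset\mathbb P^{g+1}$, and it meets $\widetilde D$ in a conic. Part of this conic sweeps out $Z$. So the conic is $L+L'$, where $L$ maps to a ruling of $Z$.

The line $L'$ cannot lie on an exceptional divisor, because no line meets all rulings of $Z$. In particular, $Y$ is not of the form $S(0,0,d)$.

Suppose that $L'$ also lies over $Z$. Since rulings are disjoint, $L'=L$, and the singular points of $C_1$ are cusps. At a general point of $D$, the differential of $Y\to\mathbb P^{g+1}$ then has image $T_Z$. So $\Lambda$ is tangent to $Z$ along a whole ruling. This is impossible on these scrolls.

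Therefore $\mathscr Y$ is binary, and $L'$ lies over $\Pi$ on both components. The strict transform $\widetilde\Pi\simeq\mathbb F_1$ has class $H-(g-2)f$.

**Step 4: the case $e=g$ does not occur.**

We first show that $\ell_Z\le\ell_\Pi$. Suppose not. Lift the $(g-2)$-dimensional space $H^0(Y_2,2H-\Sigma)=H^0((g-3)f)$ by Lemma 3.1(2). By (L1) and (L2), the leading terms on $Y_1$ lie in $H^0(Y_1,2H+\Pi)$ and have independent polar parts along $\Pi$. These polar parts lie in

$$H^0\big(\mathbb F_1,\,3H-(g-2)f\big),$$

where $H$ is the pullback of a line. This space has dimension at most one, a contradiction. So $\ell=\ell_Z$.

By Step 1, $w=w_k$ along $Z$ for some $0<k<\ell$. Let $q$ and $q'$ run through the lifts in Lemma 3.1(2) from $Y_2$ and $Y_1$, respectively. By (L2), their leading terms are $\bar u$ and $\bar u^{-1}$ times binary forms of degree $g-3$ in the ruling of $Z$, up to fixed factors. Together with $R_1$, they generate a subalgebra $A\subset R$ of volume

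$$3\int_0^1\Big(cH+\tfrac{(g-3)(1-c)}2f\Big)^2dc=3\int_0^1\big(gc^2+(g-3)c(1-c)\big)\,dc=\tfrac34V.$$

Let $\Gamma$ be the curve on the strict transform of $Z\subset Y_2$ traced by the points $L\cap L'$. Let $y$ be the leading term of $q/s_0^2$ for one $q$. Then $\mathbb C(X)=\mathbb C(Z)(y)$. Let $E$ be the monomial extension of $\operatorname{ord}_\Gamma$ in which $y$ has weight zero. The residue in (3.3) has a pole along $\Gamma$, so $a(E)\le0$.

The leading terms of all the $q$ have weight zero, because $\Gamma$ is not a ruling. Each product $qq'$ is divisible by $t^\ell$ in $\mathscr R_4$, and its leading term is a regular section on $Z$. So the leading terms of the $q'$ have nonnegative weight, and hence so does all of $A$. Thus $n(0)\le V/4$, and Lemma 2.2(1) gives $\mu(E)>0$. This is a contradiction.

**Step 5: conclusion.**

We now have $\Sigma=Z$, of degree $g+1$. It is rational, because $X$ is rationally connected. If its hyperplane section were rational, (F1) would give $h^0(Z^\nu,H)=g+3$, contrary to (3.2). So both $(Y_i,\Sigma)$ are del Pezzo pairs, and Step 1 identifies $w$. ∎

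## 5. The non-Gorenstein boundary

### 5.1. Degeneration to a double cone

We keep the assumptions of Section 4. By Propositions 4.2 and 4.3, Proposition 3.2 applies to $R$.

**Proposition 5.1.** *The two del Pezzo pairs have the same kind. Hence $X$ is not K-stable and degenerates to a K-semistable double cone. Its Gorenstein index is 2 for kind (S) and 3 for kind (V).*

*Proof.* K-semistability gives $\theta(Y_1)\le\theta(Y_2)$. If $k<\ell$, symmetry gives equality. Since $5/32<1/6$, we only need to exclude the case

$$g=5,\qquad w=\operatorname{ord}_{Y_1},\qquad Y_1\text{ a scroll},\qquad Y_2=\mathbb P(1,1,1,2).$$

We use the notation $P,C$ of (V). On $\Sigma'$ we have $H=2L+C$, where $L$ is the nef and big class defined by $(x_1:x_2:x_3)$. Since $H\cdot f=2$, it follows that $C\cdot f=0$. If $Y_1$ has a vertex, then $\widetilde\Sigma$ is negative on the contracted curve, so every conic of the pencil passes through the vertex. Hence $P$ is a smooth point of $Y_1$.

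Blow up $P\in Y_1$ and then the conic $C$. The second exceptional divisor $E'$ has $a(E')=1$. A local equation $\sigma_1$ of $\Sigma$ has order 3 along $E'$. For a function $\varphi$ regular at $P$, its leading form shows that

$$\operatorname{ord}_{E'}\varphi\ge\operatorname{ord}_P\varphi+\operatorname{ord}_\Sigma\varphi,\qquad \operatorname{ord}_{E'}\varphi\ge\min\{3,\operatorname{ord}_C(\varphi|_\Sigma)\}.\tag{5.1}$$

We estimate the mean weight on the two halves of a basis of $R_m$.

The first half is a basis of $H^0(Y_1,mH)$. On $S(1,1,2)$, these sections are the forms of degree $2m$ on $\mathbb P^3$ that vanish to order $m$ along a line. Their normalized orders at a general point have density $3\min(x^2,1)$ on $[0,2]$, with mean $21/16$. By semicontinuity, this is a lower bound at $P\in Y_1$. By (5.1), the first half has mean weight at least $\frac{21}{16}+\frac5{32}=\frac{47}{32}$.

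The second half lifts the monomials of $B(Y_2)$ that involve $u$. The lifts of $ux_i$ and $u^2$ are locally $\varphi_i/\sigma_1$ and $\varphi/\sigma_1^2$, with regular numerators. On $\Sigma$ we have $\varphi_i/\varphi_j=x_i/x_j$ and $\varphi=\varphi_2^2/x_2^2$.

Since $x_3/x_2$ is nonconstant on $C$, the function $\varphi_2$ vanishes at $P$. So the restrictions of $\varphi_1,\varphi_2,\varphi_3,\varphi$ have orders at least $2,1,1,1$ along $C$. By (5.1), every lifted generator has at least the weight assigned to it in (2.2) with $\gamma=-5/2$. The second half therefore has mean weight at least $7/12$. Altogether,

$$\mu(E')\ge\tfrac12\Big(\tfrac{47}{32}+\tfrac7{12}\Big)=\tfrac{197}{192}>a(E'),$$

a contradiction.

Thus $\mu(E)=a(E)=0$ in Proposition 3.2, and Theorem 2.1 gives the degeneration. The infimum of $\operatorname{wt}_E/m$ on $R$ is $-\operatorname{ord}_Es_0=-A_X(E)$. So $A_X(E)=1/2$ for kind (S), and $A_X(E)=2/3$ for kind (V). The generators of $\operatorname{gr}_ER$ show that $|-2K_X|$, respectively $|-3K_X|$, is base-point free. This determines the index. ∎

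### 5.2. K-semistable double cones

**Proposition 5.2.** *Let $X'$ be the double cone of Proposition 5.1. For kind (S), either $g=5$, or $g=7$ and $\Sigma=\mathbb P^1\times\mathbb P^1$. For kind (V), the threefold $X'$ degenerates to the K-polystable threefold $W/\boldsymbol\mu_3$.*

*Proof.* On $X'$, the form $\Omega$ specializes to its leading term $\frac{du}u\wedge\operatorname{Res}_\Sigma\Omega$. Let $\Gamma$ be a curve on $\Sigma'$, and extend $\operatorname{ord}_\Gamma$ monomially by giving $u$ weight zero. The resulting valuation has $a=1$, and $v$ has weight $\operatorname{ord}_\Gamma G\ge0$.

For kind (S), we have $g\le7$. The mean weight $\mu$ is at least the mean order along $\Gamma$ of the sections of the classes

$$L_c=cH+\tfrac{(g-3)(1-c)}2f_i,\qquad 0\le c\le1,\quad i=1,2.$$

Let $g=6$. Then $\Sigma'$ is the blowup of $\mathbb P^2$ in two points, possibly infinitely near. Let $\Gamma$ be the strict transform of the line through them. By semicontinuity, it suffices to bound the mean when the points are distinct.

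In that case the polygon of $L_c$ is $\big([0,2c]\times[0,\frac{3+c}2]\big)\cap\{x+y\ge c\}$, and the order along $\Gamma$ is $x+y-c$. Hence

$$\mu\ \ge\ \frac{\int_0^1\big(c(3+c)^2/4+c^3/6\big)\,dc}{\int_0^1(3c+c^2/2)\,dc}=\frac{83}{80}>1,$$

a contradiction.

Let $g=7$, and suppose that $\Sigma'$ is $\mathbb F_1$ or $\mathbb F_2$. Then $f_1=f_2$, and we take $\Gamma$ to be a fiber. The polygon of $L_c$ is a trapezoid of height $2c$ and area $4c$. Its width $h$ is nonconstant with average 2. The mean order along $\Gamma$ is $\int h^2\big/\big(2\int h\big)>1$, again a contradiction.

For kind (V), take $\Gamma=C$. Applying (2.2) to both halves gives $\mu\ge1+\frac1{12}\operatorname{ord}_CG$. So $G$ contains $y^3$, and $\mu=a$. By Theorem 2.1, the threefold (3.4) degenerates to the K-semistable threefold

$$\{x_1y+c(x_2,x_3)=0,\ uv=y^3\}.$$

Put $u=z_1^3$, $v=z_2^3$, $y=z_1z_2$ and $x_1=z_3$. This exhibits it as a quasi-étale quotient by $\boldsymbol\mu_3$ of the cubic $z_1z_2z_3+c=0$. Such quotients preserve and reflect K-semistability and K-polystability [LZhu, Zhu]. For cubic threefolds, these notions agree with GIT [LX19]. The cubic is unstable if $c$ has a multiple root. Otherwise it is the polystable cubic $W$ with three $D_4$-points. ∎

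### 5.3. Examples

**Proposition 5.3.** *The families № 9.1, 2.6, 1.4, 2.3 and 1.11 have K-polystable limits of types I, II, III, III and IV, respectively.*

*Proof.* Let $\Sigma$ be $\mathbb P^1\times\mathbb P^1$ or the smooth sextic del Pezzo surface. Its anticanonical polygon is centrally symmetric. Let $x_0\in H^0(-K_\Sigma)$ and $h_i\in H^0((g-3)f_i)$ be the central monomials. Call $G$ *central* if $Gh_1h_2$ is a nonzero multiple of $x_0^4$.

For central $G$, the threefold $X(\Sigma,f_1,f_2,G)$ is toric. Its polytope has centrally symmetric slices, and the slices at opposite heights have equal areas. So its barycenter is the origin, and it is K-polystable [BB, Ber].

It remains to give smoothings. Below, $q$ and $q'$ are nondegenerate ternary quadratic forms. We lift $G$ to a polynomial, and $G'$ denotes a general polynomial of the same degree.

*№ 9.1.* Take the product of $\mathbb P^1$ with $\{q=t(u+v),\ uv=G+tG'\}\subset\mathbb P(1,1,1,2,2)$.

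*№ 2.6.* Take $\{q=tu,\ q'=tv,\ uv=G+tG'\}\subset\mathbb P(1,1,1,2)^2$. The generic fiber is a smooth divisor of bidegree $(2,2)$ in $\mathbb P^2\times\mathbb P^2$.

*№ 1.11.* Take $\{\sigma=t(u+v),\ uv=y^3+tG'\}\subset\mathbb P(1,1,1,2,3,3)$, with $c$ having distinct roots.

For the other two families, we construct a binary model with $\ell=2$ and central $G$. Let $w$ be the valuation $w_1$. By Proposition 3.2 and Nakayama's lemma, the algebra $\bigoplus\{w\ge0\}$ is finitely generated. Its Proj has the required toric threefold as its central fiber. The polarization is anticanonical because this fiber is irreducible, so the family is a $\mathbb Q$-Gorenstein smoothing.

*№ 1.4.* In $\mathbb P^6$, consider the equations

$$x_0x_3=x_{-1}x_{-2},\qquad x_0x_{-3}=x_1x_2,\qquad x_1x_{-1}+x_2x_{-2}=x_3x_{-3}+(1-t^2)x_0^2,$$

and add $t^3$ times a general quadric to each. Then

$$(x_1x_{-1}-x_0^2)(x_2x_{-2}-x_0^2)\equiv t^2x_0^4\pmod{t^3}.$$

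The central fiber is the union of two toric quartic scrolls meeting along the smooth sextic del Pezzo surface. The congruence shows that $\ell=2$ and that $G$ is central.

*№ 2.3.* Let $Y=S(1,1,2)$ be the blowup of $\mathbb P^3$ along $\{y_1=y_2=0\}$. Take the double cover of $Y$ given by

$$z^2=(y_0y_3-y_1y_2)^2+t^2y_0y_1y_2y_3+t^3G'.$$

Its generic fiber belongs to № 2.3. Its central fiber consists of two copies of $Y$, glued along the blowup of the quadric in two opposite torus-fixed points. Again $\ell=2$ and $G$ is central. ∎

### 5.4. Proofs of main theorems

*Proof of Theorems 1.1 and 1.4.* If $V\ge20$, then $X$ is Gorenstein canonical [LX19, LZ25] and $-K_X$ is very ample [KLPZ, Theorem 3.1]. So we may assume that $5\le g\le10$.

If $Z=Y_0$, then $\mathscr X=\mathscr Y$ and $-K_X$ is Cartier and base-point free. Being klt, $X$ is Gorenstein canonical.

Otherwise, Propositions 4.2 and 4.3 give the second case of Theorem 1.4. Proposition 5.1 gives the index and shows that $X$ is not K-stable. The K-polystable degeneration of $X$ is again smoothable and non-Gorenstein. Applying the same results to it, we see that it is isomorphic to its own double cone.

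By Proposition 5.2, this double cone has type III or IV, or else $g=7$ and $\Sigma=\mathbb P^1\times\mathbb P^1$. In the last case, its defining algebra is that of type I if $f_1=f_2$, and that of type II if $f_1\ne f_2$. All four types occur by Proposition 5.3. ∎

*Proof of Theorem 1.2.* By Theorem 1.1, a non-Gorenstein limit has volume 8 or 12. The families of volume 8 are № 1.4, 1.11 and 2.3. Those of volume 12 are № 1.6, 2.5, 2.6, 3.1 and 9.1. By Proposition 5.3, it remains to exclude № 1.6, 2.5 and 3.1.

In volume 12 we have $\Sigma=\mathbb P^1\times\mathbb P^1$. So $Y_i=\mathbb P^1\times\mathbb P^2$ with $H=\mathcal O(2,1)$. The class $2f_1$ on $\Sigma$ extends to each $Y_i$ as $\mathcal O(2,0)$ or $\mathcal O(0,1)$. These extensions glue to a line bundle $L$ on $Y_0$.

Since $H^2(Y_0,\mathcal O)=0$, line bundles on $Y_0$ lift to $\mathscr Y$. We obtain $-K_{X_K}=L+L'$, where $L$ and $L'$ are nef and not big. If $f_1=f_2$, then $L$ is divisible by 2. Otherwise $L^2\cdot H=L'^2\cdot H=2$.

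In № 1.6 and 2.5, at most one ray consists of nef classes that are not big, so no such decomposition exists. In № 3.1, the nef cone is spanned by a basis $h_1,h_2,h_3$ of the Picard group, and $-K=h_1+h_2+h_3$. Up to relabeling, $\{L,L'\}=\{h_1,h_2+h_3\}$. Both classes are primitive and $h_1^2=0$, which excludes both alternatives. ∎

*Proof of Theorem 1.3.* After a base change, the ample generator of the Picard group of $X_K$ extends to a Weil divisor $A$ on $\mathscr X$ with $2A\sim-K_{\mathscr X}$. A basis $x_1,x_2,x_3$ of $H^0(\mathscr X,A)$ restricts to independent sections on $X$.

Suppose first that the products $x_ix_j$ remain independent on $X$. They extend to a basis of $H^0(\mathscr X,-K_{\mathscr X})$, so $\mathscr Y$ is a double cover of the constant family of Veronese cones. If $\mathscr X=\mathscr Y$, the Hurwitz formula shows that $X$ is a sextic in $\mathbb P(1,1,1,2,3)$. Otherwise both del Pezzo pairs have kind (V), and $X\simeq W/\boldsymbol\mu_3$.

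Suppose instead that the $x_i$ satisfy a quadratic relation on $X$. They map $X$ onto a conic, so $-K_X\sim4F+D$ as in Lemma 2.3. The $(z_1,z_2)$-adic order on $R^\sharp$ is a divisorial valuation with graded ring $R'[z_1,z_2]$. It has $A_X=2$, and $S_X=2$ by (2.1). Since $X$ is K-polystable, $X\simeq\operatorname{Proj}R'[z_1,z_2]$.

If $R'_2\neq0$, then $h^0(-K_X)\ge5+3+1$, whereas $h^0(-K_X)=7$. So $\Gamma$ is non-abelian and $X\simeq\mathbb P^3/\Gamma$. The volume gives $|\Gamma|=8$, and hence $\Gamma=Q_8$.

Finally, $W/\boldsymbol\mu_3$ occurs by Proposition 5.3. The threefold $\mathbb P^3/Q_8$ is K-polystable as a quasi-étale quotient of $\mathbb P^3$. It is the central fiber of

$$\{q(x)=t(y_1-y_2),\ z^2=y_1y_2(y_1+y_2)+tG'\}\subset\mathbb P(1,1,1,2,2,3),$$

whose generic fiber is a smooth sextic in $\mathbb P(1,1,1,2,3)$. ∎
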